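\documentclass[10pt,a4paper]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}
\setenumerate[0]{label=(\roman*)}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{coro}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemm}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{exemp}[thm]{Example}

\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\eps}{\varepsilon}
\newcommand{\abs}[1]{\lvert#1\rvert}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\dW}{\mathrm{d}_{\mathrm{W}}}
\newcommand{\dang}{\mathrm{d}_{\measuredangle}}
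\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Jac}{Jac}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\Span}{Span}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Lyapunov exponents without proximality]{H\"older continuity of Lyapunov exponents without proximality}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Le Page proved that the top Lyapunov exponent of a random matrix product is H\"older continuous in the data when the walk is strongly irreducible and proximal. We show that, for compactly supported measures on $\GL_d(\R)$, proximality is not needed. More precisely, the top exponent is H\"older continuous on a neighbourhood of an irreducible measure if and only if the support of this measure permutes no nontrivial direct sum decomposition of $\R^d$. The sum of the $k$ largest exponents has the same regularity whenever the group satisfies a Schubert condition on the Grassmannian of $k$-planes, with or without a gap after the $k$-th exponent.
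\end{abstract}

\maketitle

\section{Introduction}

Fix an integer $d\geq 2$. To a compactly supported probability measure $\mu$ on $\GL_d(\R)$ we attach independent random matrices $g_1,g_2,\dotsc$ of law $\mu$, their products $X_n=g_n\dotsm g_1$, and the Lyapunov exponents
\[
\lambda_j(\mu)=\lim_{n\to+\infty}\frac1n\,\EE\log\sigma_j(X_n),\qquad 1\leq j\leq d,
\]
where $\sigma_1\geq\dotsb\geq\sigma_d$ are the singular values. We write $\Gamma_\mu$ for the group generated by $\Supp(\mu)$ and $G_\mu^\circ$ for the identity component of its Zariski closure.

The classical proof that $\lambda_1$ is H\"older continuous in $\mu$ relies on the contraction of the projective space by the walk. For a strongly irreducible group, such a contraction exists exactly when the group is proximal, that is, when $\lambda_1>\lambda_2$ \cite{GR}. Our purpose is to find out what happens without it.

We start from an idea of He~\cite{He}. In his work on random walks on the torus, proximality is replaced by the requirement that the walk avoids the Schubert varieties of a Grassmannian. He formulates this as a property (S) of the Grassmannian $\Gr(r,d)$, where $r$ is the proximal dimension. We need it in other dimensions as well.

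\begin{defi}
Let $1\leq k<d$. The measure $\mu$ has property \eqref{eq:Sk} if
\begin{equation}\label{eq:Sk}\tag{S$_k$}
\forall V\in\Gr(k,d),\ \forall W\in\Gr(d-k,d),\ \exists g\in G_\mu^\circ,\quad gV\cap W=\{0\}.
\end{equation}
We call $\mu$ \emph{primitive} if $\Gamma_\mu$ acts irreducibly on $\R^d$ and there is no decomposition $\R^d=V_1\oplus\dotsb\oplus V_s$ into $s\geq2$ nonzero subspaces which are permuted by $\Gamma_\mu$.
\end{defi}

Property (S$_1$) is strong irreducibility, which implies primitivity. For strongly irreducible groups, (S$_r$) is He's property (S); see Lemma~\ref{lm:basic}.

Throughout, $K$ is a compact subset of $\GL_d(\R)$ and $\cP(K)$ is the set of probability measures on $K$. We use the Wasserstein distance $\dW(\mu,\mu')=\inf_\pi\int\norm{g-g'}\dd\pi(g,g')$, where $\pi$ runs over the couplings of $\mu$ and $\mu'$. For small $\eps>0$, let $\cU(\mu_0,\eps)$ be the set of measures $\mu$ with $\dW(\mu,\mu_0)<\eps$ whose support lies in the open $\eps$-neighbourhood of $\Supp(\mu_0)$. These sets form a basis of neighbourhoods of $\mu_0$ for the usual topology of the subject \cite{AEV}, in which measures converge weakly and supports converge in the Hausdorff sense.

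\subsection{Random walk on the Grassmannian}
For $g\in\GL_d(\R)$ and $V\in\Gr(k,d)$, let $\Jac(g,V)$ be the factor by which $g$ multiplies volumes in $V$. Its maximum over $V$ is $\abs{g}=\norm{\wedge^kg}$. The quantity
\[
\Delta(g,V)=\log\abs{g}-\log\Jac(g,V)\geq0
\]
can be large only if $V$ is close to a Schubert variety determined by $g$. Our basic estimate says that this is unlikely, uniformly in time and in the measure.

\begin{prop}\label{pr:tail}
In each of the two situations below there are $\eps,\kappa>0$ such that
\begin{equation}\label{eq:tail}
\forall n\geq0,\ \forall V\in\Gr(k,d),\ \forall t\geq 0,\quad \mu^{*n}\{g\mid\Delta(g,V)>t\}\leq2e^{-\kappa t}.
\end{equation}
\begin{enumerate}
\item The measure $\mu_0\in\cP(K)$ has property \eqref{eq:Sk}, and $\mu\in\cP(K)$ is any measure with $\dW(\mu,\mu_0)<\eps$.
\item We have $k=1$, the measure $\mu_0$ is primitive, and $\mu$ is any element of $\cU(\mu_0,\eps)$.
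\end{enumerate}
\end{prop}

For a fixed measure, estimates of this kind are known: see \cite[Chapter~14]{BQ} and, for Schubert varieties, \cite[Proposition~1.2]{He}. They are obtained from a proximal subrepresentation of $\wedge^r\R^d$ and depend on its Lyapunov gap. That route does not give uniformity. An arbitrarily small perturbation of $\mu_0$ can lower the proximal dimension, and the new gap is then arbitrarily small. In Corollary~\ref{cr:regular} we deduce a uniform version of the regularity of stationary measures proved in \cite[Corollary~3.6]{He}.

\subsection{Regularity of the Lyapunov exponents}
Here is Le Page's theorem, in the compactly supported case.

\begin{thm}[Le Page~\cite{LePage}]\label{thm:LePage}
Let $(\mu_t)$ be the laws of a family of random matrices with values in $K$ which depends in a uniformly H\"older way on a parameter $t$ in a compact metric space. Suppose that for every $t$,
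\begin{itemize}
\item[{\upshape(I)}] $\mu_t$ is strongly irreducible;
\item[{\upshape(P)}] $\mu_t$ is proximal.
\end{itemize}
Then $t\mapsto\lambda_1(\mu_t)$ is H\"older continuous.
\end{thm}

Much work has gone into weakening (I). Duarte and Klein~\cite{DK} and Baraviera and Duarte~\cite{BD} replaced it by weaker forms of irreducibility. Without any irreducibility, continuity is due to Bocker and Viana~\cite{BV} for $d=2$ and to Avila, Eskin and Viana~\cite{AEV} in general. Pointwise H\"older continuity was proved by Tall and Viana~\cite{TV} for $d=2$ and recently by Barrientos~\cite{Barrientos} in every dimension; see also \cite{BSTV}. All these H\"older estimates assume $\lambda_1>\lambda_2$.

Less is known when $\lambda_1=\lambda_2$. Tall and Viana~\cite{TV} obtained a pointwise log-H\"older modulus for $d=2$, and Liu and Viana~\cite{LV} obtained one at semisimple measures all of whose exponents coincide. On the other hand, Duarte, Klein and Santos~\cite{DKS} gave an example in which $\lambda_1$ is not H\"older continuous. To our knowledge it has remained open whether (P) can be removed from Theorem~\ref{thm:LePage}. We show that it can, and we find the exact condition.

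\begin{thm}\label{thm:main}
Let $\mu_0$ be a compactly supported probability measure on $\GL_d(\R)$ such that $\Gamma_{\mu_0}$ acts irreducibly on $\R^d$.
\begin{enumerate}
\item If $\mu_0$ is primitive, there are $\eps,\alpha,C>0$ such that
\[
\forall\mu,\mu'\in\cU(\mu_0,\eps),\quad\abs{\lambda_1(\mu)-\lambda_1(\mu')}\leq C\,\dW(\mu,\mu')^\alpha.
\]
\item If $\mu_0$ is not primitive, every neighbourhood of $\mu_0$ contains a measure $\mu$ with the following property. There is $c>0$ such that, for all small $\delta>0$, some $\mu_\delta\in\cU(\mu,\delta)$ satisfies
\[
\lambda_1(\mu_\delta)\geq\lambda_1(\mu)+\frac{c}{\log(1/\delta)}.
\]
\end{enumerate}
\end{thm}

Thus $\lambda_1$ is H\"older continuous near an irreducible measure if and only if that measure is primitive. In particular, Theorem~\ref{thm:LePage} holds under (I) alone. An example of Halperin \cite[Appendix~3]{ST} shows that $\alpha$ may have to be arbitrarily small.

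The Schubert condition gives access to the other exponents, and it makes the closeness of supports unnecessary. Write $\chi_k=\lambda_1+\dotsb+\lambda_k$.

\begin{thm}\label{thm:schubert}
If $\mu_0\in\cP(K)$ has property \eqref{eq:Sk}, there are $\eps,\alpha,C>0$ such that
\[
\abs{\chi_k(\mu)-\chi_k(\mu')}\leq C\,\dW(\mu,\mu')^\alpha
\]
for all $\mu,\mu'\in\cP(K)$ with $\dW(\mu,\mu_0)<\eps$.
\end{thm}

For instance, by Examples~\ref{ex:SO} and~\ref{ex:C}, all the Lyapunov exponents are H\"older continuous near $\mu_0$ in the following cases, where the perturbations are arbitrary elements of $\cP(K)$.
\begin{enumerate}
\item $\Gamma_{\mu_0}$ is dense in $\SO(d)$. Here all the exponents of $\mu_0$ are equal.
\item $\Gamma_{\mu_0}$ is Zariski dense in $\SL_2(\mathbb C)$, seen as a real subgroup of $\GL_4(\R)$. Here $\lambda_1=\lambda_2$ and $\lambda_3=\lambda_4$.
\end{enumerate}

The proofs have three steps. First, avoidance of Schubert varieties bounds the probability in \eqref{eq:tail} by $1/3$ for one large value of $t$, and this survives perturbation. Second, such a bound improves itself to an exponential tail. The argument is modelled on the inequalities of Ottaviani and Hoffmann-J\o rgensen~\cite{HJ} for sums of independent variables. Third, we compare two walks by exchanging their steps one at a time, as in Lindeberg's method. That control of the defect of additivity yields regularity of the drift is also the theme of Mathieu and Sisto~\cite{MS}, for walks on a fixed group. For primitive groups which are not strongly irreducible, the first step needs a separate and longer argument.

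Le Page also allows unbounded supports with an exponential moment. We use compactness in the second step and make no claim in that generality.

\subsection{Organisation of the article}
Section~\ref{sc:S} collects facts and examples concerning \eqref{eq:Sk}. Section~\ref{sc:grass} contains the first two steps and the proof of Proposition~\ref{pr:tail}(i). Proposition~\ref{pr:tail}(ii) is proved in Section~\ref{sc:prim}. The two theorems are deduced in Section~\ref{sc:lyap}.

\subsection{Notation convention}
We put $X_{a,b}=g_b\dotsm g_{a+1}$, so that $X_n=X_{0,n}$. For a subspace $V$, the boldface letter $\mathbf v$ denotes the wedge product of an orthonormal basis of $V$. As in \cite{He}, $\dang(V,W)=\norm{\mathbf v\wedge\mathbf w}$ for $V\in\Gr(k,d)$ and $W\in\Gr(d-k,d)$. It vanishes exactly when $V\cap W\neq\{0\}$.

For each $g$ we choose, measurably, a decomposition $g=u\diag(\sigma_1,\dotsc,\sigma_d)u'$ with $u,u'$ orthogonal, and we set
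\[
V_g^+=u\Span(e_1,\dotsc,e_k),\qquad V_g^-=u'^{-1}\Span(e_{k+1},\dotsc,e_d).
\]
Finally, $\ell$ is a number such that $\Delta(g,V)\leq\ell$ for all $g\in K$ and all $V$.

\section{The property \texorpdfstring{\eqref{eq:Sk}}{(Sk)}}\label{sc:S}

\subsection{Properties}

\begin{lemm}\label{lm:basic}
\leavevmode
\begin{enumerate}
\item {\upshape(S$_1$)} is equivalent to strong irreducibility.
\item {\upshape(S$_k$)} is equivalent to {\upshape(S$_{d-k}$)}, and to {\upshape(S$_k$)} for the image of $\mu$ under transposition.
\item If $\Gamma_\mu$ is strongly irreducible with proximal dimension $r<d$, then {\upshape(S$_r$)} is equivalent to the property {\upshape(S)} of \cite{He}: for every $W\in\Gr(d-r,d)$, the limit set in $\Gr(r,d)$ contains a plane transverse to $W$.
\end{enumerate}
\end{lemm}

\begin{proof}
Both conditions in (i) say that $G_\mu^\circ$ acts irreducibly. For (ii), note that $gV\cap W=\{0\}$ is equivalent to $g^{-1}W\cap V=\{0\}$ and to $g^*W^\perp\cap V^\perp=\{0\}$.

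By \cite[Lemmata~2.1 and~2.3]{He}, the group $\Gamma_\mu$ has (S) if and only if $G^\circ_\mu$ has. The limit set of $G_\mu^\circ$ is nonempty and invariant, so (S$_r$) implies (S). Conversely, under (S) the closure of every $G_\mu^\circ$-orbit in $\Gr(r,d)$ contains the limit set \cite[Lemma~2.2]{He}. Transversality is an open condition, so (S$_r$) follows.
\end{proof}

The next lemma is \cite[Lemma~3.5]{He} with $k$ in place of $r$. The method is Furstenberg's maximum principle~\cite{Furstenberg}.

\begin{lemm}\label{lm:null}
If $\mu$ has property \eqref{eq:Sk} and $\nu$ is a $\mu$-stationary probability measure on $\Gr(k,d)$, then $\nu\{V\mid V\cap W\neq\{0\}\}=0$ for every $W\in\Gr(d-k,d)$.
\end{lemm}

\begin{proof}
View $\nu$ as a measure on the projective space of $\wedge^k\R^d$ and let $H_W$ be the hyperplane $\{\mathbf u\mid\mathbf u\wedge\mathbf w=0\}$. Suppose the lemma is false. Consider the linear subspaces $L$ which lie in some $H_W$ and have $\nu(L)>0$, and keep those of least dimension. Two distinct ones meet in a null set. Hence the largest mass among them is attained, on a finite family $\mathcal F$.

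Since $g^{-1}H_W=H_{g^{-1}W}$, we have $\nu(g^{-1}L)\leq\nu(L)$ for $L\in\mathcal F$, with equality only if $g^{-1}L\in\mathcal F$. By stationarity, $\mu$-almost every $g$ permutes $\mathcal F$. The matrices with this property form an algebraic group, so $G_\mu^\circ$ preserves each $L\in\mathcal F$. Such an $L$ contains $\mathbf v$ for some $V\in\Gr(k,d)$, and it lies in some $H_W$. Then $gV\cap W\neq\{0\}$ for all $g\in G_\mu^\circ$, contrary to \eqref{eq:Sk}.
\end{proof}

\subsection{Examples and non-examples}

\begin{exemp}\label{ex:SO}
If $G_\mu^\circ$ contains $\SO(d)$, it is transitive on each Grassmannian, so \eqref{eq:Sk} holds for every $k$.
\end{exemp}

\begin{exemp}\label{ex:C}
Let $G_\mu^\circ$ be a connected irreducible complex algebraic subgroup of $\GL_n(\mathbb C)$, $n\geq2$, seen inside $\GL_{2n}(\R)$. By \cite[Proposition~2.5]{He} it is strongly irreducible, its proximal dimension is $2$, and it has (S). By Lemma~\ref{lm:basic}, property \eqref{eq:Sk} holds for $k=1,2,2n-2,2n-1$. For $\SL_2(\mathbb C)$ these are all the values of $k$.
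\end{exemp}

\begin{exemp}
The group $\SO(n,n)$, $n\geq2$, has (S$_1$) but not (S$_n$). Indeed, for maximal isotropic subspaces $V$ and $W$, the parity of $\dim(gV\cap W)$ does not depend on $g\in\SO(n,n)$, and it can be odd.
\end{exemp}

\begin{exemp}
The Dirac mass at a rotation of the plane is primitive unless the angle is a multiple of $\pi/2$. It is strongly irreducible only when the angle is an irrational multiple of $\pi$.
\end{exemp}

\section{Random walk on the Grassmannian}\label{sc:grass}

We begin with three deterministic inequalities.

\begin{lemm}
For $g,h\in\GL_d(\R)$ and $V\in\Gr(k,d)$,
\begin{align}
\Delta(g,V)&\leq-\log\dang(V,V_g^-),\label{eq:angle}\\
\Delta(hg,V)&\leq\Delta(g,V)+\Delta(h,gV),\label{eq:upper}\\
\Delta(hg,V)&\geq\Delta(g,V)-\Delta(h,V_g^+).\label{eq:lower}
\end{align}
\end{lemm}

\begin{proof}
The component of $(\wedge^kg)\mathbf v$ along $V_g^+$ has length $\abs{g}\dang(V,V_g^-)$, which gives \eqref{eq:angle}. We have $\Jac(hg,V)=\Jac(h,gV)\Jac(g,V)$ and $\abs{hg}\leq\abs h\abs g$, which give \eqref{eq:upper}. Evaluating on the plane $g^{-1}V_g^+$ shows that
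\begin{equation}\label{eq:prod}
\abs{hg}\geq\Jac(h,V_g^+)\abs g.
\end{equation}
Together with $\Jac(hg,V)\leq\abs h\Jac(g,V)$, this gives \eqref{eq:lower}.
\end{proof}

\subsection{Proof of Proposition~\ref{pr:tail}(i)}
Let $R\geq1$ and $0<\eta<1$. We say that $\mu$ is \emph{$(R,\eta)$-tight up to time $N$} if
\[
\forall n\leq N,\ \forall V\in\Gr(k,d),\quad\PP\bigl[\Delta(X_n,V)>R\bigr]\leq\eta.
\]
When this holds for all $N$, we say that $\mu$ is $(R,\eta)$-tight.

\begin{lemm}\label{lm:tight}
Let $\mu_0\in\cP(K)$.
\begin{enumerate}
\item If $\mu_0$ has property \eqref{eq:Sk}, there is $R$ such that all $\mu\in\cP(K)$ close enough to $\mu_0$ for $\dW$ are $(R,\frac13)$-tight.
\item If $k=1$ and $\Gamma_{\mu_0}$ is irreducible, the same holds with some $\eta<1$ in place of $\frac13$.
\end{enumerate}
\end{lemm}

\begin{proof}
We claim that there is $m\geq1$ such that, whenever $\dW(\mu,\mu_0)<1/m$,
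\begin{equation}\label{eq:cesaro}
\forall V,W,\quad\frac1m\sum_{j=1}^m\mu^{*j}\{g\mid\dang(gV,W)<1/m\}\leq\eta_m,
\end{equation}
where $\eta_m=\frac13$ in case (i) and $\eta_m=1-\frac1{m+1}$ in case (ii).

Otherwise there are counterexamples $\mu_m,V_m,W_m$ for all $m$. Along a subsequence, $W_m$ tends to some $W$ and $\frac1m\sum_{j=1}^m\mu_m^{*j}*\delta_{V_m}$ tends weakly to a $\mu_0$-stationary measure $\nu$. For every $\rho>0$, the closed set $\{\dang(\cdot,W)\leq\rho\}$ has $\nu$-measure at least $\lim\eta_m$. Hence so does $\{V\mid V\cap W\neq\{0\}\}$. In case (i) this contradicts Lemma~\ref{lm:null}. In case (ii) the support of $\nu$ spans a proper invariant subspace, which is impossible too.

Now let $1\leq j\leq m$. By \eqref{eq:upper}, a product $g$ of $j$ elements of $K$ has $\Delta(g,\cdot)\leq j\ell$. Applying \eqref{eq:lower}, then \eqref{eq:upper} and \eqref{eq:angle}, we get
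\[
\Delta(X_n,V)\leq m\ell+\Delta(X_{n+j},V)\leq2m\ell-\log\dang\bigl(X_jV,V^-_{X_{j,j+n}}\bigr).
\]
The matrix $X_{j,j+n}$ has law $\mu^{*n}$ and is independent of $X_j$. So, for $R=1+2m\ell+\log m$,
\[
\PP\bigl[\Delta(X_n,V)>R\bigr]\leq\int\mu^{*j}\{g\mid\dang(gV,V_h^-)<1/m\}\dd\mu^{*n}(h).
\]
Average over $j$ and use \eqref{eq:cesaro}.
\end{proof}

The next lemma is the self-improvement. Write
\[
D_n(V)=\Delta(X_n,V),\qquad M_n(V)=\max_{0\leq j\leq n}D_j(V).
\]

\begin{lemm}\label{lm:improve}
Let $\mu\in\cP(K)$ be $(R,\eta)$-tight up to time $n$. For all $V$ and all $t\geq0$,
\begin{align}
(1-\eta)\,\PP[M_n(V)>t]&\leq\PP[D_n(V)>t-R],\label{eq:ott}\\
\PP[D_n(V)>t+\ell+R]&\leq\eta\,\PP[M_n(V)>t].\label{eq:hj}
\end{align}
If $\eta=\frac13$, then
\begin{equation}\label{eq:exp}
\PP[M_n(V)>t]\leq2^{\,1-t/(2R+\ell)}.
\end{equation}
\end{lemm}

\begin{proof}
Let $\tau$ be the first $j$ with $D_j(V)>t$, so that $\{M_n(V)>t\}=\{\tau\leq n\}$. On this event, $t<D_\tau(V)\leq t+\ell$ by \eqref{eq:upper}. Hence \eqref{eq:lower} and \eqref{eq:upper} give
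\[
t-\Delta\bigl(X_{\tau,n},V^+_{X_\tau}\bigr)<D_n(V)\leq t+\ell+\Delta\bigl(X_{\tau,n},X_\tau V\bigr).
\]
Condition on $\tau$ and on $g_1,\dotsc,g_\tau$. The planes $V^+_{X_\tau}$ and $X_\tau V$ are then fixed and $X_{\tau,n}$ has law $\mu^{*(n-\tau)}$. So each of the two terms $\Delta(X_{\tau,n},\cdot)$ exceeds $R$ with probability at most $\eta$. The left inequality gives \eqref{eq:ott} and the right one gives \eqref{eq:hj}.

For $\eta=\frac13$, the two combine into
\[
\PP[M_n(V)>t+2R+\ell]\leq\tfrac32\,\PP[D_n(V)>t+R+\ell]\leq\tfrac12\,\PP[M_n(V)>t],
\]
and \eqref{eq:exp} follows by iteration.
\end{proof}

Proposition~\ref{pr:tail}(i) now follows from Lemma~\ref{lm:tight}(i) and \eqref{eq:exp}, with $\kappa=\frac{\log2}{2R+\ell}$.

\subsection{Stationary measure}
This subsection is not used later. When $\lambda_k(\mu)>\lambda_{k+1}(\mu)$, the planes $V^+_{g_1\dotsm g_n}$ converge almost surely by the multiplicative ergodic theorem. The law $\nu_\mu$ of the limit is $\mu$-stationary.

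\begin{coro}\label{cr:regular}
If $\mu_0\in\cP(K)$ has property \eqref{eq:Sk}, there are $\eps,\kappa>0$ such that
\[
\forall W\in\Gr(d-k,d),\ \forall\rho\in(0,1),\quad\nu_\mu\{V\mid\dang(V,W)<\rho\}\leq2\rho^\kappa
\]
for every $\mu\in\cP(K)$ with $\dW(\mu,\mu_0)<\eps$ and $\lambda_k(\mu)>\lambda_{k+1}(\mu)$.
\end{coro}

\begin{proof}
Splitting off the top singular value of $\wedge^kg^*$ gives
\[
e^{-\Delta(g^*,W^\perp)}\leq\dang(V_g^+,W)+\sigma_{k+1}(g)/\sigma_k(g).
\]
For $g=g_1\dotsm g_n$ the last term tends to $0$ almost surely. Apply Proposition~\ref{pr:tail}(i) to the transposed measures, which Lemma~\ref{lm:basic}(ii) allows, and conclude by Fatou's lemma.
\end{proof}

\section{Primitive groups}\label{sc:prim}

In this section we prove Proposition~\ref{pr:tail}(ii). So $k=1$, the measure $\mu_0$ is primitive, $\Gamma=\Gamma_{\mu_0}$, and $K$ is a compact neighbourhood of $\Supp(\mu_0)$. We write $D_n(v)$ and $M_n(v)$ for nonzero vectors $v$, and $\Sph$ for the unit sphere.

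A stationary measure may now give most of its mass to a hyperplane, so the proof of Lemma~\ref{lm:tight}(i) breaks down. We show instead that a failure of tightness would force the products to respect a finite family of subspaces. Primitivity forbids such products to be much smaller on one of these subspaces than on the whole space.

\subsection{Finite families of subspaces}
Let $\cE$ be a nonempty finite family of nonzero subspaces of $\R^d$, none contained in another, which is permuted by $\Gamma$. For a map $\pi\colon\cE\to\cE$ put
\[
\cA_\pi=\{T\in\End(\R^d)\mid\forall E\in\cE,\ TE\subset\pi(E)\}.
\]
Let $\cN$ be the set of matrices of norm $1$ lying in some $\cA_\pi$ with $\pi$ induced by an element of $\Gamma$. Let $\cN'$ be the corresponding set for the remaining maps $\pi$. Both sets are compact. Moreover $\cN$ contains the identity and is stable under $T\mapsto\gamma T/\norm{\gamma T}$ for $\gamma\in\Gamma$.

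\begin{lemm}\label{lm:clifford}
The sets $\cN$ and $\cN'$ are disjoint, and no element of $\cN$ vanishes on a member of $\cE$.
\end{lemm}

\begin{proof}
The first part of the argument is that of Clifford's theorem. The unital algebra $\cA=\cA_{\mathrm{id}}$ is normalised by $\Gamma$. If $\mathfrak r$ is its radical, $\mathfrak r\R^d$ is a proper $\Gamma$-invariant subspace, so $\mathfrak r=0$. The minimal central idempotents of $\cA$ give a direct sum decomposition of $\R^d$ which $\Gamma$ permutes. By primitivity, $\cA$ is simple.

Let $A\in\cA$ be nonzero. The identity then lies in the ideal $\cA A\cA$. Hence, for $\cA$-invariant subspaces $E$ and $E'$,
\begin{equation}\label{eq:simple}
AE\subset E'\implies E\subset E'.
\end{equation}
An element of $\cN$ has the form $\gamma A$ with $\gamma\in\Gamma$ and $A\in\cA\setminus\{0\}$. By \eqref{eq:simple} with $E'=\{0\}$, it vanishes on no $E\in\cE$. If it lies in $\cA_\pi$, then \eqref{eq:simple} gives $E\subset\gamma^{-1}\pi(E)$ for all $E\in\cE$. These inclusions must be equalities, so $\pi$ is induced by $\gamma$.
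\end{proof}

\subsection{Proof of Proposition~\ref{pr:tail}(ii)}
By \eqref{eq:exp}, it is enough to find $R$ and $\eps$ such that all measures in $\cU(\mu_0,\eps)$ are $(R,\frac13)$-tight. Suppose there are none. For each large integer $i$, choose $\mu_i\in\cU(\mu_0,1/i)$ which is not $(i,\frac13)$-tight, and write $\PP_i$ for probabilities concerning its walk.

For integers $1\leq R\leq i$, let $n(i,R)\geq1$ be the least $n$ such that $\PP_i[D_n(v)>R]>\frac13$ for some $v$. It is finite and nondecreasing in $R$. Put
\[
q_i(v;t,R)=\PP_i\bigl[M_{n(i,R)}(v)>t\bigr].
\]
This is nonincreasing in $t$ and nondecreasing in $R$. The measure $\mu_i$ is $(R,\frac13)$-tight up to time $n(i,R)-1$, and the last step adds at most $\ell$ to $D_n$. So \eqref{eq:exp} gives
\begin{equation}\label{eq:tame}
q_i(v;t,R)\leq2^{\,1-(t-\ell)/(2R+\ell)}\quad\text{for all $v$, $t$ and $i\geq R$.}
\end{equation}

Fix a nonprincipal ultrafilter $\omega$ on the integers. Below, ``for almost all $i$'' refers to $\omega$. For $v\in\Sph$ define
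\[
H(v)=\inf_{t>0}\ \inf_{O\ni v}\ \sup_{R\geq1}\ \lim_{i\to\omega}\ \sup_{u\in O}\,q_i(u;t,R),
\]
where $O$ runs over the open neighbourhoods of $v$ in $\Sph$. The function $H$ is even and upper semicontinuous. We use two properties of it. The first comes from a finite covering and the second from the definition.
\begin{itemize}
\item[(a)] If $H<a$ on a compact set $F\subset\Sph$, there is $t$ such that, for each $R$ and almost all $i$, we have $q_i(u;t,R)<a$ for all $u\in F$.
\item[(b)] Given $v\in\Sph$ and $t,b>0$, for all large $R$ and almost all $i$ there is $v'\in\Sph$ with $\norm{v'-v}<b$ and $q_i(v';t,R)>H(v)-b$.
\end{itemize}
Let $h=\max H$. Then $h\geq\frac13$. Otherwise (a), applied with $F=\Sph$, $a=\frac13$ and $R\geq t$, would contradict the definition of $n(i,R)$. Let $Z$ be the closed cone of all multiples of the vectors $v\in\Sph$ with $H(v)=h$.

\medskip
\noindent\textbf{Step 1: the walk stays close to $Z$.} We claim that for $v\in Z\cap\Sph$, $R\geq1$ and $\rho>0$,
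\begin{equation}\label{eq:stay}
\lim_{i\to\omega}\PP_i\bigl[\exists j\leq n(i,R),\ \dist(X_jv,Z)>\rho\norm{X_j}\bigr]=0.
\end{equation}
Let $F=\{u\in\Sph\mid\dist(u,Z)\geq\rho/2\}$. By semicontinuity there is $a>0$ such that $H<h-a$ on $F$. Let $0<b<\rho/2$. By (a), there is $t_1$ such that for each $R'$ and almost all $i$,
\[
\forall u\in\Sph,\quad q_i(u;t_1,R')\leq h+b-a\mathbf 1_F(u).
\]
By \eqref{eq:tame}, there is $t_2$ such that $q_i(\cdot\,;t_2,R)\leq b$ for all $i\geq R$. By (b), we can choose $R'\geq R$ and, for almost all $i$, a unit vector $v'$ with
\[
\norm{v'-v}<b\quad\text{and}\quad q_i(v';t_1+t_2,R')>h-b.
\]

Let $\tau$ be the first $j\geq0$ with $X_jv'/\norm{X_jv'}\in F$, and let $\sigma=\min(\tau,n(i,R))$. Suppose that $M_{n(i,R')}(v')>t_1+t_2$ while $M_{n(i,R)}(v')\leq t_2$. By \eqref{eq:upper}, we then have $\Delta(X_{\sigma,j},X_\sigma v')>t_1$ for some $j$ with $\sigma<j\leq n(i,R')$. The strong Markov property at time $\sigma$ gives
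\[
h-b<b+\EE_i\,q_i(X_\sigma v';t_1,R')\leq h+2b-a\,\PP_i[\tau\leq n(i,R)].
\]
Thus $\PP_i[\tau\leq n(i,R)]\leq3b/a$. For $j<\tau$ we have
\[
\dist(X_jv,Z)\leq\tfrac\rho2\norm{X_jv'}+b\norm{X_j}\leq\rho\norm{X_j}.
\]
As $b$ is arbitrarily small and $a$ does not depend on it, \eqref{eq:stay} follows.

\medskip
\noindent\textbf{Step 2: a finite family of subspaces.} Take $j=1$ in \eqref{eq:stay}. Since $\mu_i\to\mu_0$ weakly, the open set $\{g\mid\dist(gv,Z)>\rho\norm g\}$ is $\mu_0$-null. Hence $gZ\subset Z$ for all $g\in\Supp(\mu_0)$.

Finite unions of linear subspaces are stable under intersection and satisfy the descending chain condition. So there is a smallest one containing $Z$. Call it $Y$, and let $\cE$ be the family of its maximal subspaces. For $g\in\Supp(\mu_0)$, minimality gives $gY\subset Y$. The chain $(g^nY)$ stabilises, so $gY=Y$. Therefore $\Gamma$ permutes $\cE$, and we have sets $\cN$ and $\cN'$ as in Lemma~\ref{lm:clifford}.

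By Lemma~\ref{lm:tight}(ii), there are $R_0$ and $\eta_0<1$ such that $\mu_i$ is $(R_0,\eta_0)$-tight for all large $i$. Fix an integer $J$ with
\[
J\geq d\cdot\#\cE\quad\text{and}\quad J(1-\eta_0)>4d.
\]
By minimality of $Y$, for $E\in\cE$ the set $Z\cap E$ is not covered by finitely many proper subspaces of $E$. So we can choose, one after another, unit vectors $v_{E,1},\dotsc,v_{E,J}\in Z\cap E$ such that any $\dim E$ of them span $E$. When $E$ is a line, the same vector is repeated.

\medskip
\noindent\textbf{Step 3: the products stay close to $\cN$.} Put $T_j=X_j/\norm{X_j}$. We claim that for $R\geq1$ and $\beta>0$,
\begin{equation}\label{eq:nearN}
\lim_{i\to\omega}\PP_i\bigl[\dist(T_{n(i,R)},\cN)>\beta\bigr]=0.
\end{equation}
We may assume that $\beta$ is small. Suppose that a matrix $T$ of norm $1$ sends all the $v_{E,s}$ into $Z$. For each $E$, at least $d$ of the vectors $v_{E,s}$ are sent into the same member of $\cE$, and they span $E$. So $T\in\cN\cup\cN'$. By compactness, there is $\rho>0$ such that a matrix of norm $1$ which sends all the $v_{E,s}$ within distance $\rho$ of $Z$ is within distance $\beta$ of $\cN\cup\cN'$. By \eqref{eq:stay}, with probability tending to $1$ along $\omega$, we therefore have
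\[
\forall j\leq n(i,R),\quad\dist(T_j,\cN\cup\cN')\leq\beta.
\]

On this event we show by induction that $\dist(T_j,\cN)\leq\beta$. This is true for $j=0$. Suppose it is true for some $j<n(i,R)$. The matrix $g_{j+1}$ is within $1/i$ of an element of $\Supp(\mu_0)\subset\Gamma$. Hence $\dist(T_{j+1},\cN)\leq C(\beta+1/i)$, with $C$ depending only on $K$. The compact sets $\cN$ and $\cN'$ are disjoint. So for $\beta$ small and $i$ large, $T_{j+1}$ is not within $\beta$ of $\cN'$, and it must be within $\beta$ of $\cN$. This proves \eqref{eq:nearN}.

\medskip
\noindent\textbf{Step 4: conclusion.} Fix $E\in\cE$. By Lemma~\ref{lm:clifford}, an element of $\cN$ kills fewer than $d$ of the vectors $v_{E,s}$. By compactness there is $\beta\in(0,\frac1{12})$ with the following property: if $\dist(T,\cN)\leq\beta$ and $\norm{v'_s-v_{E,s}}\leq\beta$ for all $s$, then
\begin{equation}\label{eq:few}
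\#\{s\mid\norm{Tv'_s}<\beta\}\leq d-1.
\end{equation}
Let $t=R_0+\log(1/\beta)$. By (b), there is $R$ such that for almost all $i$ we can find such unit vectors $v'_s$ with $q_i(v'_s;t,R)>h-\beta>\frac14$. Apply \eqref{eq:ott}, with the constants $R_0$ and $\eta_0$, at time $n=n(i,R)$. It gives
\[
\PP_i\bigl[\norm{T_nv'_s}<\beta\bigr]\geq(1-\eta_0)/4\quad\text{for each $s$.}
\]
So the expected number of indices $s$ with $\norm{T_nv'_s}<\beta$ exceeds $d$. By \eqref{eq:nearN} and \eqref{eq:few}, it is at most $d-1+o(1)$ along $\omega$. This contradiction finishes the proof. \qed

\section{Lyapunov exponents}\label{sc:lyap}

\subsection{H\"older continuity}
Theorem~\ref{thm:main}(i) and Theorem~\ref{thm:schubert} follow from Proposition~\ref{pr:tail}, the next proposition and Jensen's inequality.

\begin{prop}
Suppose that $\mu\in\cP(K)$ satisfies \eqref{eq:tail}, and let $\alpha=\min(\kappa/2,1)$. For every $\mu'\in\cP(K)$ and every coupling $\pi$ of $\mu$ and $\mu'$,
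\[
\abs{\chi_k(\mu)-\chi_k(\mu')}\leq C\int\norm{g-g'}^\alpha\dd\pi(g,g'),
\]
where $C$ depends only on $K$, $k$ and $\kappa$.
\end{prop}

\begin{proof}
By \eqref{eq:tail}, $\EE\,e^{\alpha\Delta(X_n,V)}\leq3$ for all $n$ and $V$. Let $(g_j,g_j')$ be independent pairs of law $\pi$. Fix $n$ and consider the mixed products
\[
P_j=g_n\dotsm g_{j+1}\,g'_j\dotsm g'_1,\qquad0\leq j\leq n.
\]
For $j\geq1$ we have $P_{j-1}=Ag_jB$ and $P_j=Ag_j'B$. Here $A=X_{j,n}$ has law $\mu^{*(n-j)}$ and is independent of $(g_j,g_j',B)$.

Let $g,g'\in K$. By \eqref{eq:prod},
\[
\abs{AgB}\geq\Jac(A,gV_B^+)\Jac(g,V_B^+)\abs B\geq c\,e^{-\Delta(A,gV_B^+)}\abs A\abs B,
\]
with $c>0$ depending only on $K$ and $k$. The map $g\mapsto\wedge^kg$ is Lipschitz on $K$, so
\[
\abs{Ag'B}\leq\abs{AgB}+C\norm{g-g'}\abs A\abs B.
\]
Using $\log(1+x)\leq x^\alpha/\alpha$, we obtain
\[
\log\abs{Ag'B}-\log\abs{AgB}\leq C\norm{g-g'}^\alpha e^{\alpha\Delta(A,gV_B^+)}.
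\]
The same inequality holds with $g$ and $g'$ exchanged. Integrate first in $A$, then in the other variables. This gives
\[
\bigl\lvert\EE\log\abs{P_j}-\EE\log\abs{P_{j-1}}\bigr\rvert\leq C\int\norm{g-g'}^\alpha\dd\pi(g,g').
\]
Now $P_0$ has law $\mu^{*n}$ and $P_n$ has law $\mu'^{*n}$. Sum over $j$, divide by $n$ and let $n\to+\infty$.
\end{proof}

\subsection{Imprimitive groups}
It remains to prove Theorem~\ref{thm:main}(ii). The mechanism is the competition between two blocks with equal exponents. In dimension $2$ it lies behind the singularities studied by Derrida and Hilhorst~\cite{DH} and the example of \cite{DKS}. Write $L_n(\mu)=\EE\log\norm{X_n}$. The theorem follows from the next two lemmata.

\begin{lemm}
If $\mu_0$ is irreducible and not primitive, every neighbourhood of $\mu_0$ contains a measure $\mu$ such that, for some $c>0$,
\begin{equation}\label{eq:excess}
\forall n\geq1,\quad L_n(\mu)\geq n\lambda_1(\mu)+c\sqrt n.
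\end{equation}
\end{lemm}

\begin{proof}
Let $\R^d=V_1\oplus\dotsb\oplus V_s$, $s\geq2$, be a decomposition permuted by $\Gamma_{\mu_0}$. Let $X_n$ be the $\mu_0$-walk and put
\[
a_n=\frac1s\sum_{j=1}^s\EE\log\norm{X_n|_{V_j}}.
\]
The sequence $(a_n)$ is subadditive, because $X_n$ permutes the $V_j$. By Furstenberg and Kifer~\cite{FK}, irreducibility implies that $\frac1n\log\norm{X_nv}\to\lambda_1(\mu_0)$ almost surely for every $v\neq0$. So $a_n/n\to\lambda_1(\mu_0)$, and subadditivity gives $a_n\geq n\lambda_1(\mu_0)$.

Let $\theta>0$ be small. Let $\mu$ be the law of $\zeta g$, where $g$ has law $\mu_0$ and $\zeta$ multiplies each $V_j$ by $e^{\pm\theta}$, with fair signs independent of each other and of $g$. This measure tends to $\mu_0$ as $\theta\to0$. The $\mu$-walk $X_n'$ satisfies
\[
X_n'|_{V_j}=e^{\theta\xi_{j,n}}X_n|_{V_j},
\]
where $(\xi_{1,n})_n,\dotsc,(\xi_{s,n})_n$ are independent simple random walks, independent of $(X_n)$. In particular $\lambda_1(\mu)=\lambda_1(\mu_0)$.

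Choose an index $j$ maximising $\xi_{j,n}$, breaking ties at random. It is uniformly distributed and independent of $X_n$. Restricting $X'_n$ to this $V_j$ gives
\[
L_n(\mu)\geq a_n+\theta\,\EE\max_j\xi_{j,n}\geq n\lambda_1(\mu)+\tfrac\theta2\,\EE\abs{\xi_{1,n}-\xi_{2,n}},
\]
which implies \eqref{eq:excess}.
\end{proof}

\begin{lemm}
If $\mu$ is compactly supported and satisfies \eqref{eq:excess}, there is $c'>0$ such that, for all small $\delta>0$, some $\mu_\delta\in\cU(\mu,\delta)$ has $\lambda_1(\mu_\delta)\geq\lambda_1(\mu)+c'/\log(1/\delta)$.
\end{lemm}

\begin{proof}
Let $N$ be uniformly distributed in the unit ball of $\End(\R^d)$ for the Hilbert--Schmidt norm, and let $f=1+\delta^2N$. For invertible $A$ and $B$, there are unit singular vectors $u$ and $v$ such that $\norm{AfB}\geq\norm A\norm B\,\abs{\langle u,fv\rangle}$. The variable $\langle u,Nv\rangle$ has a density bounded in terms of $d$. Hence, for small $\delta$,
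\begin{equation}\label{eq:noise}
\EE\log\norm{AfB}\geq\log\norm A+\log\norm B-3\log(1/\delta).
\end{equation}

Let $0<p\leq\frac12$. Let $\mu_\delta$ be the law of the matrix equal to $g$ with probability $1-p$ and to $fg$ with probability $p$, where $g$ has law $\mu$ and all choices are independent. For small $\delta$ it belongs to $\cU(\mu,\delta)$.

Stop the $\mu_\delta$-walk at the $m$-th occurrence of a factor $f$. The product is then $f_mB_m\dotsm f_1B_1$, and all these factors are independent. Each $B_j$ is a $\mu$-product whose length $T$ is geometric with mean $1/p$. By the law of large numbers,
\[
\frac1m\,\EE\log\norm{B_mf_{m-1}\dotsm f_1B_1}\longrightarrow\frac{\lambda_1(\mu_\delta)}{p}.
\]
We may take expectations here because the logarithm is at most a constant times the total length in absolute value. Applying \eqref{eq:noise} repeatedly, we get
\[
\lambda_1(\mu_\delta)\geq p\,\EE L_T(\mu)-3p\log(1/\delta).
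\]
Since $\PP[T\geq1/p]\geq\frac14$, inequality \eqref{eq:excess} gives $p\,\EE L_T(\mu)\geq\lambda_1(\mu)+\frac c4\sqrt p$. With the choice $\sqrt p=c/(24\log(1/\delta))$, we find
\[
\lambda_1(\mu_\delta)\geq\lambda_1(\mu)+\frac{c^2}{192\log(1/\delta)}.\qedhere
\]
\end{proof}

\end{document}
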